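\documentclass[10pt,oneside]{amsart}
\usepackage{amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ALG}{\operatorname{ALG}}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Is}{\mathrm{Is}}
\newcommand{\Sp}{\mathrm{sp}}

\begin{document}

\title[Topology of level sets and the algorithmic threshold]{The algorithmic threshold of mean-field spin glasses is a topological threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the topology of the set of configurations with energy at least $EN$ in the even mixed $p$-spin models, with Ising or spherical spins. We prove that it changes exactly at the algorithmic threshold $\ALG$: the Krasnoselskii genus of this set is of order $N$ when $E<\ALG$, and is bounded when $E>\ALG$. For spherical spins we compute the genus to leading order at every energy. Equivalently, the min-max critical values of the Hamiltonian obey the semicircle law with edge $\ALG$, for every even mixture. The proof adapts the generalized TAP approach of Chen, Panchenko and Subag. Using many orthogonal directions, we construct deterministic corrections to the Hamiltonian that control the signature of its Hessian at all points at once, and we then apply Morse theory.
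\end{abstract}

\maketitle

\section{Introduction}

Take a function on a high-dimensional sphere and look at the set where it exceeds a given level. How does the shape of this set change as the level rises? For a quadratic form the answer is classical. The set retracts onto a great subsphere, whose dimension counts the eigenvalues above the level, and for a Gaussian form these eigenvalues follow the semicircle law. We ask the same question for Gaussian polynomials of higher degree,
\begin{equation}\label{ham}
H_N(x)=\sum_{p\geq 2\text{ even}}\frac{\beta_p}{N^{(p-1)/2}}\sum_{i_1,\ldots,i_p\leq N}g_{i_1,\ldots,i_p}x_{i_1}\cdots x_{i_p},
\end{equation}
with independent standard Gaussian coefficients, on the sphere $S_N=\{\|x\|^2=N\}$ and on the hypercube $\Sigma_N=\{-1,+1\}^N$. These are the Hamiltonians of the even mixed $p$-spin models, with spherical and Ising spins respectively.

Two energies are attached to such a model. One is the ground state energy $\OPT$, the limit of $\max H_N/N$. The other is the \emph{algorithmic threshold} $\ALG\leq\OPT$, the energy reached in polynomial time by the algorithms of Subag \cite{Su2}, Montanari \cite{Mo}, and El Alaoui, Montanari and Sellke \cite{EMS}. The inequality is strict, for example, in the pure models with $p\geq4$ (see \cite{ABC,GJ}). Huang and Sellke \cite{HS1} proved that algorithms depending on the coefficients in a Lipschitz way cannot go beyond $\ALG$. (For Ising spins, their bound is an infimum that is known to equal $\ALG$ when it is attained.) Their proof rests on a metric property: above the threshold, the level sets contain no densely branching ultrametric trees. Is $\ALG$ also visible in the \emph{topology} of the level sets?

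For the pure spherical models it is. There Euler's identity ties the spectrum of the Hessian at a critical point to its energy, and Auffinger, Ben Arous and \v{C}ern\'y \cite{ABC} showed that the critical points above an explicit energy $E_\infty$ have boundedly many ascending directions. This energy equals $\ALG$. The argument breaks down as soon as two degrees are mixed. The expected number of critical points of a given type is then exponentially large on a whole interval of energies \cite{ABA}, and the classical threshold loses its dynamical meaning \cite{FFR}. Several substitutes have been examined in the physics literature, based on counting critical points \cite{KK} or on the mean Euler characteristic \cite{KD}. To our knowledge, no topological transition has been located rigorously in any mixed model, and none has been shown to occur at $\ALG$. For Ising spins, where the available results count local maxima or TAP states (see e.g.\ \cite{MW,Bo}), the question was open even for the pure models with $p\geq 4$.

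We settle this question for all models \eqref{ham}. The level sets $A_N(E)$ are symmetric under $x\mapsto-x$, and the classical measure of the topological size of a symmetric set is its \emph{genus} $\gamma$. This is the least number of odd continuous functions with no common zero on the set. We prove that, for both kinds of spins and with high probability,
\begin{equation}\label{intro1}
\gamma(A_N(E))\geq cN\ \text{ if } E<\ALG,\qquad \gamma(A_N(E))\leq k\ \text{ if } E>\ALG,
\end{equation}
where $c>0$ and $k$ do not depend on $N$. In other words, $\ALG$ is the highest energy that survives any bounded number of odd constraints, however they are chosen. For spherical spins we also prove that
\begin{equation}\label{intro2}
\frac{\gamma(A_N(E))}{N}\longrightarrow\frac1{2\pi}\int_{2E/\ALG}^\infty\sqrt{(4-s^2)_+}\,ds .
\end{equation}
So the picture for quadratic forms persists for every even mixture, with $\ALG$, and not $\OPT$, as the edge of the spectrum.

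The main idea comes from the generalized TAP approach, introduced by Subag \cite{Su1} for spherical spins and developed by Chen, Panchenko and Subag \cite{CPS} for Ising spins. They observed that an energy averaged over many orthogonal directions around a point $x$ fluctuates so little that it can be replaced by a deterministic correction, simultaneously for all $x$. We use this at an infinitesimal scale, where the averages are sums of eigenvalues of the Hessian. For a suitable correction $T$, the function $H_N+T$ then has boundedly many convex directions at every point. For another correction, it has order $N$ convex directions at every point. Morse theory turns these two facts into \eqref{intro1}. No critical points are counted.

Several ingredients have close precedents. Uniform control of the spherical Hessian is due to Subag \cite{Su2}; see also Sellke \cite{Se}. Uniform concentration was applied to algorithmic thresholds in \cite{HS2}. Jekel, Sandhu and Shi \cite{JSS} combined the TAP correction with the spectrum of a diagonally perturbed Gaussian matrix to design an algorithm for the Sherrington-Kirkpatrick (SK) model. Bounding the homotopy dimension by the signature of a Hessian goes back to Andreotti and Frankel \cite{AF}, and the relation between genus and Morse index is classical \cite{LS}. Our duality argument follows the linear programming approach to stochastic control of Fleming and Vermes \cite{FV}.

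We do not determine whether the genus above $\ALG$ is at most one, which would make $\ALG$ the threshold for joining antipodal configurations by a path. Odd interactions and external fields destroy the symmetry that defines the genus, and are not treated.

\section{Main results}

\subsection{The model.}
We assume that the $\beta_p$ in \eqref{ham} are not all zero and that $\sum_p2^p\beta_p^2<\infty$. Then
\[
\E H_N(x)H_N(y)=N\xi\Bigl(\frac{x\cdot y}N\Bigr),\qquad \xi(t)=\sum_p\beta_p^2t^p .
\]
Since $\xi''$ is an even power of $t$ times a positive analytic function, $\sqrt{\xi''}$ is smooth on $[0,1]$. We write $q(x)=\|x\|^2/N$, and denote the ball and the solid cube by
\[
B_N=\{q(x)\leq1\},\qquad Q_N=[-1,1]^N.
\]
An event holds \emph{with high probability} if its probability is at least $1-e^{-cN}$ for some $c>0$ and all large $N$.

The algorithmic thresholds of \cite{Su2} and \cite{EMS} are
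\begin{equation}\label{alg}
\ALG_{\Sp}=\int_0^1\!\sqrt{\xi''(t)}\,dt,\qquad
\ALG_{\Is}=\sup_u\int_0^1\!\sqrt{\xi''(t)}\,\E u_t\,dt .
\end{equation}
The supremum is over \emph{admissible controls}. These are the processes $u_t\geq0$, progressively measurable with respect to a Brownian motion $W$, such that $\E u_t^2=1$ for $t\in[0,1)$ and the martingale $M_t=\int_0^tu_s\,dW_s$ stays in $[-1,1]$.

\subsection{Level sets and their genus.}
For spherical spins, let
\[
A_N^{\Sp}(E)=\{x\in S_N: H_N(x)\geq EN\}.
\]
For Ising spins, let $A_N^{\Is}(E)$ be the union of all faces of $Q_N$ whose vertices all satisfy $H_N(\sigma)\geq EN$. This is the cubical complex spanned by the configurations of energy at least $EN$. Its edges are the single spin flips between them.

The Krasnoselskii genus $\gamma(A)$ of a compact set $A=-A$ is the least $k$ for which there is an odd continuous map $A\to\R^k\setminus\{0\}$. By convention $\gamma(\emptyset)=0$, and $\gamma(A)=\infty$ if $0\in A$. We use three standard properties (see \cite[Chapter II.5]{St}):
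\begin{enumerate}
\item[(G1)] if there is an odd continuous map $A\to A'$, then $\gamma(A)\leq\gamma(A')$;
\item[(G2)] $\gamma(A\cup A')\leq\gamma(A)+\gamma(A')$;
\item[(G3)] $\gamma(S_N)=N$.
\end{enumerate}

\subsection{The topological threshold.}
Our main result concerns Ising spins.

\begin{thm}[Ising spins]\label{thmIs}
The following statements hold.
\begin{itemize}
\item[$(i)$] If $E>\ALG_{\Is}$, there is $k=k(\xi,E)$ such that $\gamma(A_N^{\Is}(E))\leq k$ with high probability.
\item[$(ii)$] If $E<\ALG_{\Is}$, there is $c=c(\xi,E)>0$ such that $\gamma(A_N^{\Is}(E))\geq cN$ with high probability.
\end{itemize}
\end{thm}

For spherical spins we obtain the whole profile. Let $\rho$ be the semicircle law on $[-2,2]$. For $\alpha\in[0,1]$, define $s_\alpha\in[-2,2]$ by $\rho([s_\alpha,2])=\alpha$.

\begin{thm}[Spherical spins]\label{thmSp}
The following statements hold.
\begin{itemize}
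\item[$(i)$] If $E>\ALG_{\Sp}$, there is $k=k(\xi,E)$ such that $\gamma(A_N^{\Sp}(E))\leq k$ with high probability.
\item[$(ii)$] For all $E\in\R$ and $\eps>0$, with high probability,
\[
\Bigl|\frac1N\gamma\bigl(A_N^{\Sp}(E)\bigr)-\rho\Bigl(\Bigl[\frac{2E}{\ALG_{\Sp}},\infty\Bigr)\Bigr)\Bigr|\leq\eps .
\]
\end{itemize}
\end{thm}

\subsection{Min-max values and giant cycles.}
In either model, define
\[
E_{N,k}=\sup\{E:\gamma(A_N(E))\geq k\}.
\]
Thus $E_{N,1}=\max H_N/N$. On the sphere, $E_{N,1}\geq\cdots\geq E_{N,N}$ are the Lusternik-Schnirelmann critical values of $H_N/N$, which reduce to the eigenvalues when $H_N$ is quadratic. The two theorems immediately give the following.

\begin{cor}[Min-max values]
If $k_N\to\infty$ and $k_N/N\to0$, then $E_{N,k_N}\to\ALG$ in probability, in both models. For spherical spins, if $k_N/N\to\alpha\in(0,1)$, then $E_{N,k_N}\to\frac12s_\alpha\ALG_{\Sp}$ in probability.
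\end{cor}

In particular, every spherical model \eqref{ham} has, with high probability, critical points with energy arbitrarily close to $\ALG_{\Sp}$.

\begin{remark}[Homological percolation]
For $0\notin A$, let $\iota(A)$ be the number of degrees $j$ for which radial projection induces a nonzero map
\[
H_j(A/\pm;\mathbb Z_2)\to H_j(\R P^{N-1};\mathbb Z_2),
\]
in \v{C}ech homology. These are the degrees $0,\ldots,\iota(A)-1$. The number $\iota(A)$ is the index of Fadell and Rabinowitz \cite{FR}. It satisfies (G1)--(G3) and $\iota\leq\gamma$. Our proofs use only upper bounds on $\gamma$ and these three properties, so both theorems also hold for $\iota$. In the language of Bobrowski and Skraba \cite{BS}, they locate the thresholds for giant $j$-cycles as $j\to\infty$.
\end{remark}

\begin{remark}[The SK model]
When $\xi$ is quadratic, the zero-temperature order parameter has full support \cite{OAI}, and then $\ALG_{\Is}=\OPT$ by \cite{EMS}. The level sets of the SK model therefore have genus of order $N$ at every energy below the ground state. For pure $p\geq4$, there is instead an interval of energies where they are non-empty and have bounded genus.
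\end{remark}

\section{Outline of the method and further results}

\subsection{Many orthogonal directions at every point.}
Let $\lambda_1\geq\lambda_2\geq\cdots$ denote the eigenvalues of a symmetric matrix. Functions of one variable act on vectors coordinatewise, and $\la y\ra=N^{-1}\sum_iy_i$ is the average of the coordinates of $y$.

The top eigenvalue of $\nabla^2H_N(x)$ deviates from its mean with probability $e^{-O(N)}$, so it cannot be controlled at all points $x$. The average of the top $k$ eigenvalues is an average over $k$ orthogonal directions, and it deviates with probability $e^{-ckN}$. For large $k$ this beats the number of points, and also the number of diagonal perturbations.

\begin{thm}[Uniform spectral estimates]\label{thmHess}
Fix $\eps>0$, $K\geq1$ and $\alpha\in(0,1)$. There are $k\geq1$ and $c>0$ such that, with high probability, the following hold for all $x\in B_N$ and $d\in[-K,K]^N$. Here $v=\xi''(q(x))$ and $D=\diag(d)$.
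\begin{itemize}
\item[$(i)$] For every $z>\max_id_i$,
\[
\lambda_k\bigl(\nabla^2H_N(x)+D\bigr)\leq z+v\Bigl\la\frac1{z-d}\Bigr\ra+\eps.
\]
\item[$(ii)$] For every $u\in[0,K]^N$ with $\la u^2\ra=1$,
\[
\lambda_{\lceil cN\rceil}\bigl(\nabla^2H_N(x)+D\bigr)\geq2\sqrt v\,\la u\ra+\la u^2d\ra-\eps.
\]
\item[$(iii)$] $\lambda_{\lceil\alpha N\rceil}(\nabla^2H_N(x))\leq s_\alpha\sqrt v+\eps$.
\end{itemize}
\end{thm}

\subsection{From the Hessian to the genus.}
A function on a closed set is called smooth if it has a smooth extension to a neighbourhood of the set. The only topological input is the next lemma.

\begin{lem}\label{lemTop}
Let $\mathcal K$ be $B_N$ or $Q_N$, and let $\Psi$ be a smooth even function on $\mathcal K$. If $\lambda_k(\nabla^2\Psi(x))<0$ for all $x\in\mathcal K$, then
\[
\gamma\bigl(\{x\in\mathcal K:\Psi(x)\geq b\}\bigr)\leq k\quad\text{for all } b>\Psi(0).
\]
\end{lem}

We will apply it to $\pm(H_N+T)$, where the correction $T$ has the form $T(x)=N\Theta(q(x),x)$. By the chain rule, as quadratic forms on $x^\perp$,
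\begin{equation}\label{chain}
\nabla^2T(x)=N\nabla_x^2\Theta(t,x)+2\,\partial_t\Theta(t,x)\,I,\qquad t=q(x).
\end{equation}
We also recall that if two symmetric matrices $A,A'$ agree as quadratic forms on a hyperplane, then
\begin{equation}\label{interlace}
\lambda_{k+1}(A)\leq\lambda_k(A').
\end{equation}

\subsection{TAP corrections for Ising spins.}
On the sphere, a function of $q(x)$ alone is a sufficient correction. On the cube, as in \cite{CPS}, it must depend on the empirical distribution of the coordinates. We call $(V,\nu)$ a \emph{supersolution} if $V(t,a)$ is smooth on $[0,1]\times[-1,1]$, $\nu(t)$ is continuous, and
\begin{equation}\label{super}
\partial_tV+\sqrt{\xi''(t)}\,u+\frac{u^2}2\partial_{aa}V+\frac{\nu(t)}2(1-u^2)\leq0\ \text{ for all } u\geq0,\qquad V(1,\cdot)\geq0.
\end{equation}
Replacing $V$ by its even part in $a$ preserves \eqref{super} and the value $V(0,0)$.

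To see the connection with \cite{CPS}, let $\Lambda_\zeta(t,a)$ be the concave conjugate of the solution of the Parisi PDE with a smooth order parameter $\zeta$. Put $\nu(t)=-\int_t^1\xi''\zeta$ and
\[
V(t,a)=\Lambda_\zeta(t,a)-\frac12\int_t^1\!s\xi''(s)\zeta(s)\,ds+\frac{\nu(t)}2(a^2-t).
\]
Then $\la V(q(x),x)\ra$ is the generalized TAP functional of \cite{CPS}, and the Parisi PDE says that the maximum over $u$ in \eqref{super} is zero. The monotonicity of $\zeta$ plays no role in this computation. This is why $\ALG$, rather than $\OPT$, appears in our results. We will not use the Parisi PDE itself. The next theorem supplies smooth near-optimizers without assuming that any variational problem has a minimizer.

\begin{thm}[Duality]\label{thmDual}
The following statements hold.
\begin{itemize}
\item[$(i)$] $\ALG_{\Is}$ is the infimum of $V(0,0)$ over all supersolutions.
\item[$(ii)$] For every $\delta>0$ there is a smooth function $u\colon[0,1]\times\R\to(0,\infty)$, even and $4$-periodic in the second variable, such that the solution of $dM_t=u(t,M_t)\,dW_t$ with $M_0=0$ satisfies $\E u(t,M_t)^2=1$ for all $t$, and
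\[
\int_0^1\!\sqrt{\xi''(t)}\,\E u(t,M_t)\,dt\geq\ALG_{\Is}-\delta,\qquad \E(|M_1|-1)^2\leq\delta.
\]
\end{itemize}
\end{thm}

Part $(i)$ produces a correction with few convex directions, and part $(ii)$ produces one with many. Define the odd map $P\colon\R^N\to Q_N$ by $P(x)_i=\max(-1,\min(1,2x_i))$.

\begin{thm}[Two TAP corrections]\label{thmPot}
For every $\eps>0$ there are constants $k,C,c>0$ and deterministic smooth even functions $T_N^+$ on $Q_N$ and $T_N^-$ on $B_N$ such that, with high probability, the following hold.
\begin{itemize}
\item[$(i)$] $T_N^+(0)\leq(\ALG_{\Is}+\eps)N$, and everywhere on $Q_N$,
\[
T_N^+\geq0,\qquad \|\nabla^2T_N^+\|\leq C,\qquad \lambda_k\bigl(\nabla^2(H_N+T_N^+)\bigr)<0.
\]
\item[$(ii)$] $T_N^-(0)\geq(\ALG_{\Is}-\eps)N$, and everywhere on $B_N$,
\[
\lambda_{\lceil cN\rceil}\bigl(\nabla^2(H_N+T_N^-)\bigr)>0.
\]
Moreover, if $x\in S_N$ and $\sigma$ is a vertex of the smallest face of $Q_N$ containing $P(x)$, then $H_N(\sigma)\geq H_N(x)+T_N^-(x)-\eps N$.
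\end{itemize}
\end{thm}

\subsection{Maps of a random seed.}
Part $(i)$ also gives an obstruction for algorithms. Unlike the one in \cite{HS1}, it allows arbitrary dependence on the disorder, and restricts only the dependence on the random initialization.

\begin{cor}\label{corLip}
For every $\eps>0$ there is $C$ such that, with high probability, the following holds for all $n$ and $\ell$. If $g$ is a standard Gaussian vector in $\R^n$, and $f\colon\R^n\to Q_N$ is $\ell$-Lipschitz with $\E_gf(g)=0$, then
\[
\E_gH_N(f(g))\leq(\ALG_{\Is}+\eps)N+C\ell^2 .
\]
\end{cor}

The resulting range $\ell=o(\sqrt N)$ is optimal whenever $\ALG_{\Is}<\OPT$. To see this, take $f(g)=\tanh(\Lambda g_1)\sigma^*$ for a ground state $\sigma^*$ and a large constant $\Lambda$.

The remaining sections are arranged as follows. In Section \ref{secMain} we deduce Theorems \ref{thmIs} and \ref{thmSp} and Corollary \ref{corLip} from the statements above. Theorem \ref{thmHess} is proved in Section \ref{secHess}, and the two parts of Theorem \ref{thmPot} in Sections \ref{secPlus} and \ref{secMinus}. Section \ref{secAn} contains the proofs of Lemma \ref{lemTop} and Theorem \ref{thmDual}, and of the regularity estimates stated next.

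\section{The genus of the level sets}\label{secMain}

We will work throughout on the event of the following standard lemma.

\begin{lem}\label{lemReg}
There is $L=L(\xi)$ such that, with high probability, $H_N$ is smooth on $\{q(x)<2\}$ and
\begin{equation}\label{reg}
\|\nabla^jH_N(x)\|\leq LN^{1-j/2}\quad\text{for } x\in B_N,\ j=1,2,3.
\end{equation}
Moreover, for every $\eps>0$, with high probability $H_N\geq(E-\eps)N$ on $A_N^{\Is}(E)$ for all $E$.
\end{lem}

\subsection{Proof of Theorem \ref{thmSp}}
Fix $\alpha\in[0,1)$ and $\eps>0$. If $\alpha>0$, let $j=\lceil\alpha N\rceil$. If $\alpha=0$, let $j$ be the constant $k$ of Theorem \ref{thmHess}. By part $(iii)$ of that theorem, or by part $(i)$ with $d=0$, with high probability
\[
\lambda_j(\nabla^2H_N(x))\leq s_\alpha\sqrt{\xi''(q(x))}+\eps\quad\text{for all } x\in B_N.
\]
Define
\[
\Psi(x)=H_N(x)-N\int_0^{q(x)}\Bigl(\frac{s_\alpha}2\sqrt{\xi''(t)}+\eps\Bigr)dt .
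\]
By \eqref{chain} and \eqref{interlace}, $\lambda_{j+1}(\nabla^2\Psi)\leq-\eps$ on $B_N$. Also $\Psi(0)=0$, and $\Psi=H_N-N(\frac12s_\alpha\ALG_{\Sp}+\eps)$ on $S_N$. Lemma \ref{lemTop} gives
\[
\gamma\bigl(A_N^{\Sp}(E)\bigr)\leq j+1\quad\text{for all } E>\tfrac12s_\alpha\ALG_{\Sp}+\eps .
\]
Since $\eps$ is arbitrary, the case $\alpha=0$ proves $(i)$.

Write $F(E)=\rho([2E/\ALG_{\Sp},\infty))$. If $F(E)<\alpha<1$, then $E>\frac12s_\alpha\ALG_{\Sp}$. Together with the trivial bound $\gamma\leq N$, this proves the upper bound in $(ii)$. Since $-H_N$ has the same law as $H_N$, it also shows that, with high probability,
\[
\gamma\bigl(\{x\in S_N:H_N(x)\leq EN\}\bigr)\leq N(F(-E)+\eps)=N(1-F(E)+\eps).
\]
This set and $A_N^{\Sp}(E)$ cover $S_N$, so (G2) and (G3) give the lower bound. \qed

\subsection{Proof of Theorem \ref{thmIs}}
For $(i)$, write $E=\ALG_{\Is}+3\eps$ and let $\Psi=H_N+T_N^+$. By Lemma \ref{lemReg} and Theorem \ref{thmPot} $(i)$, on $A_N^{\Is}(E)$ we have
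\[
\Psi\geq H_N\geq(\ALG_{\Is}+2\eps)N>\Psi(0).
\]
Lemma \ref{lemTop} on $Q_N$ gives $\gamma(A_N^{\Is}(E))\leq k$.

For $(ii)$, write $E=\ALG_{\Is}-3\eps$, and let $\Psi=H_N+T_N^-$ and $j=\lceil cN\rceil$. On $B_N$,
\[
\lambda_{N-j+1}(-\nabla^2\Psi)=-\lambda_j(\nabla^2\Psi)<0 .
\]
Lemma \ref{lemTop} applied to $-\Psi$ shows that $\{x\in B_N:\Psi(x)\leq\Psi(0)-\eps N\}$ has genus at most $N-j+1$. By (G1)--(G3), the set
\[
A=\{x\in S_N:\Psi(x)\geq\Psi(0)-\eps N\}
\]
has genus at least $j-1$. By Theorem \ref{thmPot} $(ii)$, $P$ maps $A$ into $A_N^{\Is}(E)$, and (G1) finishes the proof. \qed

\subsection{Proof of Corollary \ref{corLip}}
Let $\Psi=H_N+T_N^+$, let $W$ be a Brownian motion in $\R^n$, and put $M_t=\E[f(W_1)\,|\,W_t]$. Then $M_0=0$, $M_t\in Q_N$, and $dM_t=J_t\,dW_t$, where $J_t=\E[\nabla f(W_1)\,|\,W_t]$ has norm at most $\ell$. The Hessian of $\Psi$ has norm at most $L+C$ and fewer than $k$ positive eigenvalues. Hence $\tr(J_t^{\mathsf T}\nabla^2\Psi(M_t)J_t)\leq k(L+C)\ell^2$. By It\^o's formula,
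\[
\E_gH_N(f(g))\leq\E_g\Psi(f(g))\leq\Psi(0)+\tfrac12k(L+C)\ell^2.\qquad\qed
\]

\section{Uniform spectral estimates}\label{secHess}

In this section we prove Theorem \ref{thmHess}. Let $G$ be a GOE matrix with $\E G_{ij}^2=(1+\delta_{ij})/N$. For fixed $x$ and $e_1,\ldots,e_4\perp x$, differentiating the covariance of $H_N$ gives
\[
\E\,\nabla^2H_N(x)[e_1,e_2]\,\nabla^2H_N(x)[e_3,e_4]=\frac vN\bigl((e_1\cdot e_3)(e_2\cdot e_4)+(e_1\cdot e_4)(e_2\cdot e_3)\bigr).
\]
We can therefore couple $\nabla^2H_N(x)$ with $\sqrt v\,G$ so that they agree as quadratic forms on $x^\perp$.

For $\eta\in(0,1)$, let $\mathcal N_\eta$ be the product of an $\eta\sqrt N$-net of $B_N$ and an $\eta$-net of $[-K,K]^N$ in the supremum norm, chosen so that
\begin{equation}\label{net}
|\mathcal N_\eta|\leq(3/\eta)^N(3K/\eta)^N .
\end{equation}
By \eqref{reg}, replacing $(x,d)$ by a nearby point of $\mathcal N_\eta$ changes $\nabla^2H_N(x)+D$ by at most $(L+1)\eta$ in operator norm. It changes $v$ by at most $2\xi'''(1)\eta$.

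\subsection{Proof of $(i)$}
Denote
\[
e(v,d)=\inf_{z>\max_id_i}\Bigl(z+v\Bigl\la\frac1{z-d}\Bigr\ra\Bigr).
\]
Shifting $z$ shows that
\begin{equation}\label{econt}
|e(v,d)-e(v',d')|\leq\|d-d'\|_\infty+2|v-v'|^{1/2}.
\end{equation}
For unit vectors $y,y'$ we have $\E(y\cdot Gy-y'\cdot Gy')^2\leq4\|y-y'\|^2/N$. Let $g$ be a standard Gaussian vector. By the Sudakov-Fernique inequality, for $z>\max_id_i$,
\[
\E\lambda_1(\sqrt v\,G+D)\leq z+\E\max_{y\in\R^N}\Bigl(2\sqrt{v/N}\,g\cdot y-y\cdot(z-D)y\Bigr)=z+v\Bigl\la\frac1{z-d}\Bigr\ra .
\]
Now consider the average of the top $k$ eigenvalues,
\[
X=\frac1k\sum_{j\leq k}\lambda_j(\sqrt v\,G+D)=\max_{y_1,\ldots,y_k}\frac1k\sum_{j\leq k}y_j\cdot(\sqrt v\,G+D)y_j,
\]
where the maximum is over orthonormal families. We have just shown that $\E X\leq e(v,d)$. By orthogonality, the $k$ terms of the last sum are independent, so their average has variance $2v/(kN)$. Gaussian concentration and \eqref{interlace} give
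\[
\mathbb P\Bigl(\lambda_{k+1}\bigl(\nabla^2H_N(x)+D\bigr)>e(v,d)+\frac\eps2\Bigr)\leq\exp\Bigl(-\frac{kN\eps^2}{16\,\xi''(1)}\Bigr).
\]
Using \eqref{econt}, choose $\eta$ so small that passing to $\mathcal N_\eta$ costs at most $\eps/2$. Then choose $k$ so large that the last bound times \eqref{net} is at most $e^{-N}$. This proves $(i)$ with $k+1$ in place of $k$. \qed

\subsection{Proof of $(ii)$ and $(iii)$}
Let $\rho_v$ be the semicircle law of variance $v$, let $\mu_d$ be the empirical measure of $d$, and let $\boxplus$ denote free convolution. We use two classical facts.
\begin{enumerate}
\item[(a)] If $\mu_d\to\mu$ and $v\to v_0$ as $N\to\infty$, with $d$ bounded, then the expected spectral measure of $\sqrt v\,G+D$ converges to $\mu\boxplus\rho_{v_0}$ (Pastur \cite{Pa}). The map $(\mu,v)\mapsto\mu\boxplus\rho_v$ is weakly continuous.
\item[(b)] If $\mu$ has compact support with maximum $a_\mu$, then the maximum of the support of $\mu\boxplus\rho_v$ equals $\inf_{z>a_\mu}\bigl(z+v\int(z-a)^{-1}\mu(da)\bigr)$ (Biane \cite{Bi}).
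\end{enumerate}

If $\varphi$ is $1$-Lipschitz, then $N^{-1}\tr\varphi(\sqrt v\,G+D)$ is a $(\sqrt{2v}/N)$-Lipschitz function of independent standard Gaussian variables. It therefore concentrates at speed $N^2$. By (a) and compactness, for bounded $\varphi$ its mean differs from $\int\varphi\,d(\mu_d\boxplus\rho_v)$ by $o(1)$, uniformly in $v\leq\xi''(1)$ and $d\in[-K,K]^N$.

The measures $\mu_d\boxplus\rho_v$ live on a fixed compact interval, so finitely many test functions control the L\'evy distance to them. By \eqref{interlace} and a union bound over $\mathcal N_\eta$ with small $\eta$, we obtain the following for every $\delta>0$. With high probability, for all $x$ and $d$,
\begin{equation}\label{levy}
\text{the spectral measure of } \nabla^2H_N(x)+D \text{ is within L\'evy distance } \delta \text{ of } \mu_d\boxplus\rho_v.
\end{equation}
With $d=0$ and $\delta$ small, this gives $(iii)$.

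For $(ii)$, consider a probability measure $\pi$ on pairs $(a,u)\in[-K,K]\times[0,K]$ with $\int u^2d\pi=1$. Let $\mu$ be its first marginal, and put
\[
\ell(\pi,v)=\int(2\sqrt v\,u+u^2a)\,d\pi.
\]
For $z>a_\mu$, integrate the inequality $u^2(z-a)+v/(z-a)\geq2\sqrt v\,u$ against $\pi$. By (b), the support of $\mu\boxplus\rho_v$ has maximum at least $\ell(\pi,v)$. Hence
\[
(\mu\boxplus\rho_v)\bigl((\ell(\pi,v)-\eps/2,\infty)\bigr)>0.
\]
The left side is lower semicontinuous in $(\pi,v)$, which ranges over a compact set. It is therefore at least $2c$ for some $c>0$. Apply this to the empirical measure of the pairs $(d_i,u_i)$, and use \eqref{levy} with $\delta<\min(c,\eps/2)$. This proves $(ii)$. \qed

\section{A correction with few convex directions}\label{secPlus}

In this section we prove Theorem \ref{thmPot} $(i)$, with $3\eps$ in place of $\eps$. Letting $u\to\infty$ and taking $u=0$ in \eqref{super}, we see that every supersolution satisfies
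\begin{equation}\label{two}
\partial_{aa}V\leq\nu,\qquad\partial_tV\leq-\nu/2.
\end{equation}
By Theorem \ref{thmDual} $(i)$, there is an even supersolution with $V(0,0)\leq\ALG_{\Is}+\eps$. Add $\eps(2-t-a^2)$ to it, and call the result $V$ again. It is still a supersolution, and now
\[
V(0,0)\leq\ALG_{\Is}+3\eps,\qquad \nu-\partial_{aa}V\geq2\eps.
\]
Moreover, the first inequality in \eqref{super} holds with $-\eps$ on the right. Maximizing over $u$ gives
\begin{equation}\label{hjb}
2\,\partial_tV+\nu+\frac{\xi''}{\nu-\partial_{aa}V}\leq-2\eps .
\end{equation}
We define
\[
T_N^+(x)=\sum_{i\leq N}V(q(x),x_i).
\]
Its value at the origin is $NV(0,0)$, and its Hessian is bounded because $V$ is smooth.

Fix $x\in Q_N$, and put $t=q(x)$ and $d_i=\partial_{aa}V(t,x_i)$. By \eqref{chain}, on $x^\perp$,
\[
\nabla^2(H_N+T_N^+)(x)=\nabla^2H_N(x)+\diag(d)+2\la\partial_tV(t,x)\ra I .
\]
Apply Theorem \ref{thmHess} $(i)$ with $z=\nu(t)$, followed by \eqref{interlace} and \eqref{hjb}. This gives
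\[
\lambda_{k+1}\bigl(\nabla^2(H_N+T_N^+)(x)\bigr)\leq\Bigl\la\nu(t)+\frac{\xi''(t)}{\nu(t)-\partial_{aa}V(t,x)}+2\,\partial_tV(t,x)\Bigr\ra+\eps\leq-\eps .
\]

It remains to check that $T_N^+(x)\geq0$. For $t=1$ this is part of \eqref{super}. For $t<1$, let $\mu$ be the empirical measure of $x$, and let $\bar\mu$ be the measure on $\{-1,1\}$ with the same mean. By \eqref{two}, $V(s,a)-\nu(s)a^2/2$ is concave in $a$, so
\[
\int V(s,\cdot)\,d(\bar\mu-\mu)\leq\frac{\nu(s)}2(1-t).
\]
For $s\in[t,1]$, set $\mu_s=\frac{1-s}{1-t}\mu+\frac{s-t}{1-t}\bar\mu$. The last bound and \eqref{two} give $\frac d{ds}\int V(s,\cdot)\,d\mu_s\leq0$. Therefore
\[
T_N^+(x)=N\int V(t,\cdot)\,d\mu\geq N\int V(1,\cdot)\,d\bar\mu\geq0.\qquad\qed
\]

\section{A correction with many convex directions}\label{secMinus}

In this section we prove Theorem \ref{thmPot} $(ii)$, with $2\eps$ in place of $\eps$. The natural correction is the value function of a near-optimal control. It does not suffice by itself, because the constraint $\la u^2\ra=1$ holds only when the coordinates of $x$ are distributed like $M_t$. We add a penalty for the predicted future violations of this constraint. Its time derivative will pay for the present violation.

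\subsection{Rounding.}
Choose $\Lambda$ such that $6Lw^{1/4}\leq\eps+\Lambda w$ for all $w\geq0$, and let
\[
U(a)=\Lambda\cos^2(\pi a/2).
\]
Take $x\in S_N$ and put $w=\la\cos^2(\pi x/2)\ra$. We have $(1-a^2)_+\leq2|\cos(\pi a/2)|$ and $\la x^2\ra=1$, so
\[
\la(|x|-1)^2\ra\leq\la|1-x^2|\ra=2\la(1-x^2)_+\ra\leq4\sqrt w .
\]
Let $\sigma$ be a vertex of the smallest face containing $P(x)$. Then $\sigma_i$ has the sign of $x_i$ whenever $|x_i|\geq1/2$. Hence $|\sigma_i-x_i|\leq3\,\bigl||x_i|-1\bigr|$ for all $i$, and $\|\sigma-x\|\leq6w^{1/4}\sqrt N$. By \eqref{reg},
\begin{equation}\label{round}
H_N(\sigma)\geq H_N(x)-N\la U(x)\ra-\eps N .
\end{equation}

\subsection{Definition of the correction.}
Take $u$ and $M$ from Theorem \ref{thmDual} $(ii)$. Since $U(a)\leq\Lambda\pi^2(|a|-1)^2/4$, we can choose $\delta\leq\eps$ so small that $\E U(M_1)\leq\eps$. Let $\E_{t,a}$ denote expectation for the diffusion started from $M_t=a$. For $0\leq t\leq s\leq1$, define
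\[
\phi(t,a)=\E_{t,a}\Bigl[\int_t^1\!\sqrt{\xi''(r)}\,u(r,M_r)\,dr-U(M_1)\Bigr],\qquad
\psi_s(t,a)=\E_{t,a}\,u(s,M_s)^2-1 .
\]
These functions are even and periodic in $a$, are smooth in all variables, and solve
\begin{equation}\label{kolm}
\partial_t\phi+\frac{u^2}2\partial_{aa}\phi=-\sqrt{\xi''}\,u,\qquad \partial_t\psi_s+\frac{u^2}2\partial_{aa}\psi_s=0 .
\end{equation}
For $t\in[0,1]$ and $x\in\R^N$, put
\[
Y_s=\la\psi_s(t,x)\ra,\qquad R^2=\int_t^1Y_s^2\,ds,\qquad
\Theta(t,x)=\la\phi(t,x)\ra-\omega(t)R^2+\eps t .
\]
The smooth weight $\omega>0$ will be chosen below. We define
\[
T_N^-(x)=N\Theta(q(x),x).
\]
Since $\psi_s(0,0)=0$, we have $T_N^-(0)=N\phi(0,0)\geq(\ALG_{\Is}-2\eps)N$. On $S_N$ we have $T_N^-=-N\la U(x)\ra+\eps N$, so \eqref{round} gives the last assertion of the theorem.

\subsection{The Hessian.}
Fix $x\in B_N$ and $t=q(x)$. All functions below are evaluated at $(t,x_i)$. Write
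\[
m=\la u^2\ra,\qquad Y=Y_t=m-1,\qquad Z=\la\partial_t\phi\ra-2\omega\int_t^1Y_s\la\partial_t\psi_s\ra\,ds .
\]
Differentiating $\Theta$ gives
\begin{equation}\label{ders}
N\nabla_x^2\Theta=\diag(d)-\Gamma,\qquad \partial_t\Theta=Z-\omega'R^2+\omega Y^2+\eps,
\end{equation}
where
\[
d_i=\partial_{aa}\phi-2\omega\int_t^1Y_s\,\partial_{aa}\psi_s\,ds,\qquad
\Gamma=\frac{2\omega}N\int_t^1\partial_a\psi_s(t,x)\,\partial_a\psi_s(t,x)^{\mathsf T}ds .
\]
The matrix $\Gamma$ is positive semidefinite. Both $\tr\Gamma$ and $\|d\|_\infty$ are bounded by a constant $K$ that does not depend on $N$ or $x$. By \eqref{kolm},
\begin{equation}\label{ud}
\tfrac12\la u^2d\ra=-\sqrt{\xi''(t)}\,\la u\ra-Z .
\end{equation}

Since $u$ is bounded above and away from zero, we may apply Theorem \ref{thmHess} $(ii)$ to the vector $(u(t,x_i)/\sqrt m)_{i\leq N}$, with accuracy $\eps/2$. Let
\[
\Delta=\tfrac12\lambda_{\lceil cN\rceil}\bigl(\nabla^2H_N(x)+\diag(d)\bigr)+\partial_t\Theta .
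\]
By \eqref{ders} and \eqref{ud},
\[
\Delta\geq\sqrt{\xi''(t)}\,\la u\ra\Bigl(\frac1{\sqrt m}-\frac1m\Bigr)+Z\Bigl(1-\frac1m\Bigr)-\omega'R^2+\omega Y^2+\frac{3\eps}4 .
\]
Both brackets are $O(|Y|)$, and $|Z|=O(1+\omega R)$, with constants that depend only on $\xi$, $u$ and $U$. So there is $C>0$, \emph{not depending on $\omega$}, such that the sum of the first two terms is at least
\[
-C|Y|-C\omega R|Y|\geq-\frac{C^2}{2\omega}-\frac{C^2\omega}2R^2-\omega Y^2 .
\]
We now choose
\[
\omega(t)=\frac{2C^2}\eps\,e^{C^2(1-t)}.
\]
Then $-\omega'=C^2\omega$ and $C^2/(2\omega)\leq\eps/4$, and therefore $\Delta\geq\eps/2$.

This means that $\nabla^2H_N(x)+\diag(d)+2\,\partial_t\Theta\,I\succeq\eps I$ on a subspace of dimension $\lceil cN\rceil$. On the other hand, $\Gamma\prec\eps I$ on a subspace of codimension at most $K/\eps$. By \eqref{chain} and \eqref{ders}, $\nabla^2(H_N+T_N^-)(x)$ is positive definite on the intersection of these two subspaces with $x^\perp$. The intersection has dimension at least $cN-K/\eps-1$, which proves the claim with $c/2$ in place of $c$. \qed

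\section{Topological and analytical results}\label{secAn}

\subsection{Proof of Lemma \ref{lemTop}}
Let $A=\{x\in\mathcal K:\Psi(x)\geq b\}$, which we may assume to be non-empty. Extend $\Psi$ to a smooth even function near $\mathcal K$. By compactness, there is $r>1$ such that $\lambda_k(\nabla^2\Psi)$ is negative and bounded away from zero on $r\mathcal K$. Let $\Omega$ be the interior of $r\mathcal K$, and let
\[
h(x)=\log(r^2N-\|x\|^2)\ \text{ if }\mathcal K=B_N,\qquad h(x)=\sum_i\log(r^2-x_i^2)\ \text{ if }\mathcal K=Q_N.
\]
This function is even and concave on $\Omega$, and it tends to $-\infty$ at the boundary. For $\delta>0$ and a symmetric matrix $J$, put
\[
f(x)=\Psi(x)+\delta h(x)+x\cdot Jx .
\]
If $\delta$ and $J$ are small, then $\lambda_k(\nabla^2f)<0$ on $\Omega$ and $f(0)<\min_Af$. The map $J\mapsto Jx$ is onto for $x\neq0$. By the parametric Sard theorem, we can therefore choose $J$ so that all critical points of $f$ in $\Omega\setminus\{0\}$ are non-degenerate.

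Let $b'$ be a regular value of $f$ with $f(0)<b'<\min_Af$, and let $X=\{x\in\Omega: f(x)\geq b'\}$. This is a compact manifold with boundary. It contains $A$, and $x\mapsto-x$ acts freely on it. The function $-f$ descends to a Morse function on $X/\pm$, which attains its maximum on the boundary and whose critical points have index at most $k-1$. By \cite[Section 3]{Mi}, $X/\pm$ is homotopy equivalent to a CW complex of dimension at most $k-1$.

The double cover $X\to X/\pm$ is classified by a map into $\R P^\infty$. By cellular approximation, this map is homotopic to one with values in $\R P^{k-1}$. The latter lifts to an odd map from $X$ to the unit sphere of $\R^k$. Hence $\gamma(A)\leq\gamma(X)\leq k$. \qed

\subsection{Proof of Theorem \ref{thmDual}}
Let $\mathsf D$ be the infimum in $(i)$. For a supersolution and an admissible control, It\^o's formula and \eqref{super} give
\[
0\leq\E V(1,M_1)\leq V(0,0)-\int_0^1\!\sqrt{\xi''(t)}\,\E u_t\,dt,
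\]
because the term containing $\nu$ has mean zero. Thus $\mathsf D\geq\ALG_{\Is}$. We will prove $(ii)$ with $\mathsf D$ in place of $\ALG_{\Is}$, and then deduce that $\ALG_{\Is}\geq\mathsf D$.

\smallskip
\emph{Step 1: a Lagrange multiplier.} Substituting $u=\tan\theta$ turns the first condition in \eqref{super} into
\[
\cos^2\theta\,\Bigl(\partial_tV+\frac\nu2\Bigr)+\frac{\sin^2\theta}2(\partial_{aa}V-\nu)+\sqrt{\xi''}\sin\theta\cos\theta\leq0
\]
on the compact set $\mathcal Z=[0,1]\times[-1,1]\times[0,\pi/2]$. Both conditions hold strictly for $V=1+C(2-t-a^2)$ and $\nu=0$, when $C$ is large.

We use the Lagrange duality theorem \cite[Section 8.6]{Lu}. It applies to a linear objective $l(y)$ with affine constraints $\mathcal Gy\leq0$ in the space of continuous functions on a compact set, when the infimum is finite and some $y$ satisfies the constraints strictly. It provides a finite positive measure $\varpi$ such that $l(y)+\int\mathcal Gy\,d\varpi$ is at least the infimum, for all $y$.

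In our case $\varpi$ consists of a measure $\varpi_0$ on $\mathcal Z$ and a measure $\mathsf m_1$ on $[-1,1]$. Let $\mathsf m$, $\mathsf b$ and $\mathsf r$ be the projections to the variables $(t,a)$ of $\cos^2\theta\,\varpi_0$, $\sin^2\theta\,\varpi_0$ and $\sin\theta\cos\theta\,\varpi_0$. An affine function that is bounded below is constant. Therefore $\int\sqrt{\xi''}\,d\mathsf r\geq\mathsf D$, and for all $V$ and $\nu$,
\begin{equation}\label{fp}
V(0,0)+\int\partial_tV\,d\mathsf m+\frac12\int\partial_{aa}V\,d\mathsf b=\int V(1,\cdot)\,d\mathsf m_1,\qquad \int\nu\,d\mathsf m=\int\nu\,d\mathsf b .
\end{equation}
After symmetrization, all these measures are even in $a$.

Taking $V$ to depend only on $t$ shows that $\mathsf m_1$ is a probability measure, and that the time marginals of $\mathsf m$ and $\mathsf b$ are both Lebesgue measure. The time marginal of $\mathsf r$ then has a density $h(t)\in[0,1]$, with $\int_0^1\sqrt{\xi''}\,h\,dt\geq\mathsf D$. Taking $V=a^2$ shows that $\mathsf m_1$ is supported on $\{-1,1\}$.

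Extend $\mathsf m$ by $dt\,\delta_0$ for $t<0$ and by $dt\,\mathsf m_1$ for $t>1$. Extend $\mathsf b$, $\mathsf r$ and $h$ by zero. Then \eqref{fp} says that $\partial_t\mathsf m=\frac12\partial_{aa}\mathsf b$ in the sense of distributions on $\R^2$.

\smallskip
\emph{Step 2: smoothing.} Fix a small $\eta>0$ and put $t_1=1+2\eta$. Let $\kappa$ be a smooth probability density supported in $[\eta,2\eta]$, and let $p_v$ be the heat kernel of variance $v$ on the circle $\R/4\mathbb Z$. For $t>0$, define
\[
\hat{\mathsf m}(t,a)=\int\kappa(t-t')\,p_{\eta t}(a-a')\,\mathsf m(dt',da'),
\]
and define $\hat{\mathsf b}$ and $\hat{\mathsf r}$ in the same way. Then $\hat{\mathsf m}>0$, and
\[
\partial_t\hat{\mathsf m}=\tfrac12\partial_{aa}(\hat u^2\hat{\mathsf m}),\qquad\text{where }\ \hat u^2=\eta+\hat{\mathsf b}/\hat{\mathsf m}.
\]
For $t\leq\eta$ we have $\hat{\mathsf m}=p_{\eta t}$ and $\hat u^2=\eta$. So $\hat u$ is smooth on $[0,t_1]\times\R$, positive, even and $4$-periodic.

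Let $d\hat M_t=\hat u(t,\hat M_t)\,dW_t$ with $\hat M_0=0$. By uniqueness for the forward equation on the circle, $\hat M_t$ modulo $4$ has density $\hat{\mathsf m}(t,\cdot)$. Consequently
\[
s(t):=\E\hat u(t,\hat M_t)^2=\eta+\int_0^1\kappa(t-t')\,dt',\qquad \E\hat u(t,\hat M_t)\geq(\kappa*h)(t).
\]
The inequality holds because $\hat{\mathsf r}^2\leq\hat{\mathsf m}\hat{\mathsf b}$ by Cauchy-Schwarz. Note that $\eta\leq s\leq1+\eta$, and that $s=1+\eta$ on $[2\eta,1+\eta]$. The clock $\tau(t)=\int_0^ts$ satisfies $\tau(t)=t+O(\eta)$ and $\tau(t_1)=1+\eta t_1$. Let $t_0<t_1$ solve $\tau(t_0)=1$, and for $t\leq t_0$ set
\[
u(\tau(t),a)=\hat u(t,a)/\sqrt{s(t)},\qquad M_{\tau(t)}=\hat M_t .
\]
Then $M$ is the diffusion with coefficient $u$, and $\E u(t,M_t)^2=1$ for all $t$. Moreover,
\[
\int_0^1\!\sqrt{\xi''(t)}\,\E u(t,M_t)\,dt=\int_0^{t_0}\!\sqrt{\xi''(\tau(t))\,s(t)}\;\E\hat u(t,\hat M_t)\,dt\geq\mathsf D-O(\eta).
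\]

We turn to the terminal condition. Modulo $4$, the variable $\hat M_{t_1}$ has law $\mathsf m_1*p_{\eta t_1}$. So the odd integer $n$ nearest to $\hat M_{t_1}$ satisfies $\E(\hat M_{t_1}-n)^2\leq\eta t_1$. Also $\E(\hat M_{t_1}-M_1)^2=\eta t_1$. Since $\E M_1^2=1$, it follows that
\[
\E(|n|-1)^2\leq\E n^2-1=O(\sqrt\eta),\qquad\text{and hence}\qquad \E(|M_1|-1)^2=O(\sqrt\eta).
\]
This proves $(ii)$ with $\mathsf D$ in place of $\ALG_{\Is}$.

\smallskip
\emph{Step 3: an admissible control.} Take $u$ and $M$ from Step 2, with accuracy $\delta$, and set $u=1$ for $t>1$. Let $T$ be the first time that $|M_t|=1$. Redefine
\[
s(t)=\E[u(t,M_t)^2;\,t<T],\qquad \tau(t)=\int_0^ts=\E M_{t\wedge T}^2 .
\]
Since $u$ is bounded above and away from zero, $s>0$ and $\tau$ maps $[0,\infty)$ onto $[0,1)$. The process $\tilde u_{\tau(t)}=u(t,M_t)\mathbf 1_{t<T}/\sqrt{s(t)}$ is an admissible control for the time-changed Brownian motion.

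On $[0,1]$ we have $s\leq1$, and
\[
\int_0^1(1-s)=1-\tau(1)=\E[1-M_1^2;\,T>1]\leq2\sqrt\delta .
\]
Also $\E[u(t,M_t);\,t\geq T]\leq\sqrt{1-s(t)}$ for $t\leq1$. Therefore
\[
\ALG_{\Is}\geq\int_0^1\!\sqrt{\xi''(\tau(t))\,s(t)}\;\E[u(t,M_t);\,t<T]\,dt\geq\mathsf D-O(\delta^{1/4}).
\]
Letting $\delta\to0$ completes the proof. \qed

\subsection{Proof of Lemma \ref{lemReg}}
By the Sudakov-Fernique inequality, the tensor $(g_{i_1,\ldots,i_p})$ has expected norm at most $p\sqrt N$ as a multilinear form on unit vectors. By Gaussian concentration, with high probability its norm is at most $2p\sqrt N$ for all $p$ simultaneously. The $j$th derivative of the $p$th term of \eqref{ham} then has norm at most
\[
2|\beta_p|\,p^{j+1}q(x)^{(p-j)/2}N^{1-j/2}.
\]
Since $\beta_p=O(2^{-p/2})$, these bounds are summable for $q(x)<2$. This gives smoothness and \eqref{reg}.

For $x\in Q_N$, let $\sigma,\sigma'$ be independent samples from the product measure on $\Sigma_N$ with mean $x$, and let $\bar H_N(x)=\E_\sigma H_N(\sigma)$. Clearly $\bar H_N\geq EN$ on $A_N^{\Is}(E)$. It therefore suffices to show that $|H_N-\bar H_N|\leq\eps N$ on $Q_N$ with high probability.

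Both $x\cdot\sigma/N$ and $\sigma\cdot\sigma'/N$ have mean $q(x)$ and variance at most $1/N$. By Taylor's formula,
\[
\E\bigl(H_N(x)-\bar H_N(x)\bigr)^2=N\Bigl(\xi(q(x))-2\,\E\xi\Bigl(\frac{x\cdot\sigma}N\Bigr)+\E\xi\Bigl(\frac{\sigma\cdot\sigma'}N\Bigr)\Bigr)\leq\frac32\xi''(1).
\]
A union bound then gives $|H_N-\bar H_N|\leq\eps N/2$ on a grid of any fixed mesh $\eta$. Suppose that $\|x-x'\|_\infty\leq\eta$. By \eqref{reg}, $|H_N(x)-H_N(x')|\leq L\eta N$. Coupling the two product measures coordinatewise gives $|\bar H_N(x)-\bar H_N(x')|\leq L\sqrt{2\eta}\,N$. Taking $\eta$ small finishes the proof. \qed

\end{document}
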